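\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lem}[teo]{Lemma}
\newtheorem{conj}[teo]{Conjecture}

\newcommand{\CC}{{\mathbb C}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\TT}{{\mathbb T}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\lto}{\longrightarrow}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Lie}{Lie}

\title[Real analytic closures of holomorphic flows]{Real analytic closures of holomorphic flows on abelian varieties.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $A$ be a complex abelian variety, or any compact complex torus. We prove that the closure of an entire curve in the real analytic Zariski topology of $A$ is a translate of a real subtorus. This follows from a Schwarz lemma: every real analytic subset of $A$ is hyperbolic modulo the union of the complex lines it contains, with only a polylogarithmic loss near that union.
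\end{abstract}

\maketitle

\section{Introduction.}

Throughout, $A=\CC^n/\Lambda$ is a compact complex torus with a flat hermitian metric, $\pi\colon\CC^n\lto A$ is the quotient map and $\Delta$ is the open unit disc. Following Ullmo and Yafaev \cite{UY1}, we call a translate of a real subtorus a \emph{real weakly special} subvariety. The theorem of Bloch and Ochiai (\cite{Bl}, \cite{Oc}, \cite{Ka}) reads as follows.

\begin{teo}\label{bloch}
If $A$ is an abelian variety and $f\colon\CC\lto A$ is holomorphic, then the Zariski closure of $f(\CC)$ is a coset of an abelian subvariety.
\end{teo}

Ullmo and Yafaev \cite{UY2} studied the Zariski closure of $\pi(X)$ for $X$ definable in an o-minimal structure. They observed that their result recovers some cases of theorem \ref{bloch}, but does not apply to the curve $(e^z,e^{iz})$. They also conjectured that real weakly special subvarieties govern the topological closure of $\pi(X)$. Peterzil and Starchenko \cite{PS} proved a corrected form of this conjecture.

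In this paper we show that real weakly special subvarieties govern arbitrary entire curves too. The topological closure is not the right object here. For an elliptic curve $E$, consider
$$
f\colon\CC\lto E^4,\qquad f(z)=(e^z,e^{2z},e^{-z},e^{-2z}).
$$
This curve lies in no proper real weakly special subvariety. It does lie in $(W\times E^2)\cup(E^2\times W)$, where $W$ is the image of $\{(t,t^2):|t|\le1\}$, and this is a closed subanalytic set of codimension two. So even subanalytic sets are too general.

By a \emph{real analytic subset} of $A$ we mean the zero set of a real analytic function $A\lto\RR$. Complex subvarieties are examples. Our first result is the following.

\begin{teo}\label{main1}
Let $f\colon\CC\lto A$ be holomorphic. A real analytic subset of $A$ which contains $f(\CC)$ also contains the smallest real weakly special subvariety containing $f(\CC)$.

In particular, if the lift of $f$ to $\CC^n$ lies in no complex affine hyperplane, then no non-zero real analytic function on $A$ vanishes on $f(\CC)$.
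\end{teo}

There is no hypothesis on the growth of $f$. Theorem \ref{bloch} follows, because the Zariski closure of a subgroup is a subgroup.

We obtain theorem \ref{main1} from a statement about discs. For a real analytic subset $Z\subset A$, define the \emph{special locus} $\Sp(Z)$ as the union of the sets $x+\pi(\CC v)$, with $v\ne0$, which are contained in $Z$. Proposition \ref{special} shows that $\Sp(Z)$ is a real analytic subset, and that $\Sp(Z)\neq Z$ when $Z$ is irreducible with finite stabiliser.

\begin{teo}\label{main2}
Let $Z$ be a real analytic subset of $A$. There is a constant $C$ such that every holomorphic map $f\colon\Delta\lto A$ with $f(\Delta)\subset Z$ and $f(0)\notin\Sp(Z)$ satisfies
$$
|f'(z)|\le\left(\frac{2+\log^+\big(1/\dist(f(0),\Sp(Z))\big)}{1-|z|}\right)^{C}\qquad(z\in\Delta).
$$
\end{teo}

If $\Sp(Z)$ is empty, the logarithm is read as $0$. The case $z=0$ bounds the Kobayashi--Royden metric of $Z$ from below near any point outside $\Sp(Z)$. Hence the pseudo-distance defined by chains of holomorphic discs in $Z$ separates two distinct points unless both lie in $\Sp(Z)$. This is the hyperbolicity predicted by Lang for varieties of general type. When $Z$ contains no line it follows from Brody's lemma, as in Green \cite{Gr}. For complex subvarieties of abelian varieties it is a theorem of Yamanoi \cite{Ya}. To our knowledge, theorems \ref{main1} and \ref{main2} are new already for real analytic hypersurfaces.

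The logarithm cannot be removed. We use a Levi-flat hypersurface of the kind studied by Ohsawa \cite{Oh}. Let $E=\CC/2\pi(\ZZ+i\ZZ)$, let $\varphi$ be a meromorphic function on $E$ with a simple zero, and put
$$
Z=\Big\{(x,y)\in E^2:\ \im\frac{e^{-i\re x}\varphi(y)}{1+|\varphi(y)|^2}=0\Big\}.
$$
Then $\Sp(Z)=E\times\varphi^{-1}\{0,\infty\}$. The equation $\varphi(y)=e^{ix}$ defines a holomorphic map from a half-plane $\im x\gg0$ to $Z$, at distance comparable to $e^{-\im x}$ from $\Sp(Z)$. So $|f'(0)|$ can be as large as a multiple of the logarithm. This map descends to a punctured disc and does not extend over the puncture. Thus the big Picard theorem fails for real analytic sets.

The usual proofs of theorem \ref{bloch} rely on line bundles and on the first main theorem of Nevanlinna theory. These are not available for a real analytic function $P$, since $\log|P\circ f|$ has no reason to be subharmonic. Our substitute is the following inequality.

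\begin{teo}\label{three}
Let $P\colon A\lto[-1,1]$ be real analytic. There is a constant $C$ with the following property. If $L\ge2$, if $f\colon\Delta\lto A$ is holomorphic with $|f'|\le L$, and if $b\subset\Delta$ is a disc of radius $1/L$, then
$$
\sup_{|z|\le1-1/L}|P\circ f|\ \le\ e\,\Big(\sup_b|P\circ f|\Big)^{1/L^C}.
$$
\end{teo}

Analytic continuation along a chain of small discs gives this only with $e^{CL}$ in place of $L^C$, which is too weak for our purpose.

The strategy is as follows. If $P\circ f$ is very small on a disc, o-minimality provides a complex analytic set inside $\{P=0\}$ which passes very close to the image of that disc. In section \ref{sec2} we continue this set along $f$, and prove theorem \ref{three} by potential theory. In section \ref{sec3} we study discs on which $f'$ is large. On such a disc $f$ equidistributes along a subtorus, and this allows an induction on the dimension. Section \ref{sec4} describes the special locus, and section \ref{sec5} completes the proofs.

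We do not determine the best exponent in theorem \ref{main2}. The example above suggests the following.

\begin{conj}
In theorem \ref{main2} one has
$$|f'(0)|\le C\big(1+\log^+(1/\dist(f(0),\Sp(Z)))\big).$$
\end{conj}

\section{Proof of theorem \ref{three}.}\label{sec2}

We will take quotients by real subtori, so we work with harmonic maps to $\TT^k=\RR^k/\ZZ^k$. For a real analytic function $P\colon\TT^k\lto\RR$ and a holomorphic map $f$ with values in $\CC^k$, write
$$P_f=P(\re f).$$
A basis of $\Lambda$ identifies $A$ with $\TT^{2n}$, and there is an injective $\CC$-linear map $J\colon\CC^n\lto\CC^{2n}$ with $\pi(w)=\re Jw \bmod \ZZ^{2n}$. Theorem \ref{three} is therefore a case of the following.

\begin{prop}\label{harm}
Let $P\colon\TT^k\lto[-1,1]$ be real analytic. There is $C$ such that for $L\ge2$, for $f\colon\Delta\lto\CC^k$ holomorphic with $|f'|\le L$, and for any disc $b\subset\Delta$ of radius $1/L$,
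$$
\sup_{|z|\le1-1/L}|P_f|\le e\,\Big(\sup_b|P_f|\Big)^{1/L^C}.
$$
\end{prop}

We may assume $P\neq0$. In this section $C$ denotes large constants which depend only on $P$ and may change from line to line. We write $B(x,r)$ for open balls in $\CC^k$ and $\Delta(z,r)$ for open discs in $\CC$.

\subsection{Segre sets.}
Put
$$\Phi(x,y)=P\Big(\frac{x+\ol y}2\Big).$$
After multiplying the norm of $\CC^k$ by a constant, $\Phi$ is defined and bounded on a neighbourhood of $\{|x-y|\le100\}$. It is holomorphic in $x$, and $\Phi(y,x)=\ol{\Phi(x,y)}$. It is invariant when both variables are translated by the same element of $\ZZ^k+i\RR^k$. So the centres of the balls below can always be moved into a fixed compact set.

Let $B=B(x,10)$. For $S\subset B$ put
$$S^\perp=\{y\in B:\Phi(y,s)=0\text{ for all }s\in S\}.$$
We call these complex analytic sets the \emph{Segre sets} of $B$. We say that $S$ is \emph{null} if $S\subset S^\perp$. On a null set $P(\re y)=0$, so null Segre sets have dimension less than $k$. The use of Segre sets to extend complex germs inside a real analytic set goes back to Diederich and Forn\ae ss \cite{DF}.

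\begin{lem}\label{segre}
There is $N$, depending only on $P$, with the following properties.
\begin{enumerate}
\item Every Segre set is of the form $S^\perp$ with $|S|\le N$.
\item For each $q$, the union of the $q$-dimensional components of a Segre set has $2q$-volume at most $N$.
\item Strictly increasing chains of Segre sets have length at most $N$.
\end{enumerate}
Moreover, if $S$ is null then $S^{\perp\perp}$ is a null Segre set containing $S$.
\end{lem}

\begin{proof}
For fixed $j$, the sets $S^\perp$ with $|S|\le j$ form a bounded family definable in $\RR_{an}$. Their volumes are thus bounded. So are their numbers of irreducible components, these being the numbers of connected components of their regular loci (see \cite{DM}).

Given any $S$, define finite subsets $\emptyset=S_0\subset S_1\subset\cdots$ of $S$ as follows. For each component of $S_j^\perp$ not contained in $S^\perp$, add to $S_j$ a point $s\in S$ such that $\Phi(\cdot,s)$ does not vanish identically on that component. By induction, the components of $S_j^\perp$ not contained in $S^\perp$ have dimension at most $k-j$, and $|S_j|$ is bounded in terms of $j$. Hence $S_{k+1}^\perp=S^\perp$. This proves (1) and (2).

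Attach to a Segre set its numbers of components of dimensions $k,k-1,\dots,0$. This vector is bounded, and it increases lexicographically under strict inclusion. This proves (3).

Finally, $S\subset S^\perp$ implies $S\subset S^{\perp\perp}\subset S^\perp$, so $\Phi$ vanishes on $S^{\perp\perp}\times S^{\perp\perp}$.
\end{proof}

\begin{lem}\label{approx}
There is $C$ such that the following holds. Let $0<\epsilon\le1/C$ and let $S\subset B(x,1)$ satisfy $|\Phi|\le\epsilon$ on $S\times S$. Then there is a null Segre set $F$ of $B(x,10)$ with $\dist(s,F)\le\epsilon^{1/C}$ for all $s\in S$.
\end{lem}

\begin{proof}
Otherwise we have a counterexample $(x_\nu,S_\nu,\epsilon_\nu)$ for each $C=\nu$, with $x_\nu$ bounded. Pass to a non-principal ultrapower $\RR^*$ of $\RR_{an}$, and let $(x,S,\epsilon)$ be the resulting triple. The convex subring
$$\cO=\{t\in\RR^*:|t|\le\epsilon^{-1/j}\text{ for all }j\ge1\}$$
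has maximal ideal $\fm=\{t:|t|\le\epsilon^{1/j}\text{ for some }j\ge1\}$. We use a theorem of van den Dries and Lewenberg (\cite{DL}, 2.12 and 4.2). Since $\RR_{an}$ is polynomially bounded, any convex subring $\cO\supset\RR$ contains an elementary substructure $K$ of $\RR^*$ with $\cO=K\oplus\fm$.

For $s\in S$, let $s^\circ$ be the point with real coordinates in $K$ which is congruent to $s$ modulo $\fm$. Let $s,t\in S$. As $\Phi$ is Lipschitz, the real and imaginary parts of $\Phi(s^\circ,t^\circ)$ lie in $\fm$. As $\Phi$ is definable, they lie in $K$. They are therefore zero.

By lemma \ref{segre}(1) the Segre sets form a definable family, so that lemma transfers to $\RR^*$. For each finite set $G$ of points $s^\circ$ we get a null Segre set $G^{\perp\perp}\supset G$, increasing with $G$. Since chains are bounded, one of these sets, say $F$, contains every $s^\circ$. Represent $F$ by a sequence of null Segre sets $F_\nu$, and choose $s_\nu\in S_\nu$ with $\dist(s_\nu,F_\nu)>\epsilon_\nu^{1/\nu}$. The resulting $s\in S$ is congruent modulo $\fm$ to no point of $F$, a contradiction.
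\end{proof}

\subsection{Potentials.}
Let $0\le q<k$. Let $Y$ be a closed complex analytic subset of $B(x,5)$, empty or of pure dimension $q$, with volume at most $N$. For $y\in B(x,2)$ and $0<s\le1$ put
$$
n_Y(y,s)=\frac{q!}{\pi^qs^{2q}}\vol_{2q}\big(Y\cap B(y,s)\big).
$$
By Lelong's theorem this is non-decreasing in $s$, and is at least $1$ if $y\in Y$. It is bounded by an integer $c_{\max}$ depending only on $N$ and $k$. For $0\le c\le c_{\max}$ define
$$
d_c(Y,y)=\int_0^1\big(n_Y(y,s)-c\big)^+\,\frac{ds}s\ \in[0,\infty].
$$
This quantity is large when more than $c$ sheets of $Y$ pass very close to $y$. It depends only on $Y\cap B(y,1)$, and it increases with $Y$.

For two such sets, let $Y\sqcap Y'$ be the union of their common components, and let $Y\ominus Y'$ be the union of the other components of $Y$. Both operations commute with restriction to open sets. We have
\begin{equation}\label{e1}
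d_c(Y,y)\le d_c(Y\sqcap Y',y)+d_0(Y\ominus Y',y).
\end{equation}
The density $n_Y(y,s)$ vanishes for $s\le\dist(y,Y)$. Comparing with a ball centred at a nearest point of $Y$, we see that it is at least $3/4$ for $s\ge C\dist(y,Y)$. Hence
\begin{equation}\label{e2}
\tfrac34\log^+\frac1{\dist(y,Y)}-C\le d_0(Y,y)\le C\log^+\frac1{\dist(y,Y)}.
\end{equation}
By monotonicity we also have
\begin{equation}\label{e3}
d_c(Y,y)\ge t\quad\Longrightarrow\quad n_Y(y,s)>c\ \text{ for } e^{-t/c_{\max}}<s\le1.
\end{equation}

The next lemma combines the potential of Lelong and Skoda \cite{Sk} with Kiselman's attenuation of singularities \cite{Ki2}.

\begin{lem}\label{psh}
On $B(x,2)$, the function $-d_c(Y,\cdot)$ is the sum of a plurisubharmonic function and a function bounded by $C$.
\end{lem}

\begin{proof}
For $v\in\CC^{k+1}\setminus\{0\}$, put $\kappa(v)=\log|v|^2$ if $q=0$ and $\kappa(v)=-|v|^{-2q}/q$ otherwise. A direct computation gives
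$$
dd^c\big(\kappa\,(dd^c|v|^2)^q\big)=(dd^c\log|v|^2)^{q+1}\ge0.
$$
Fix a smooth cut-off function $\chi\geq 0$, equal to $1$ on $B(x,4)$ and compactly supported in $B(x,5)$. For $y\in B(x,2)$ and $0<|w|<1$ put
$$
U(y,w)=\int_{a\in Y}\chi(a)\,\kappa(y-a,w)\,(dd^c|a|^2)^q.
$$
This is the integral over the fibre $Y$ of $\chi$ times the pull-back of $\kappa\,(dd^c|v|^2)^q$ under $(y,w,a)\mapsto(y-a,w)$. As the current $[Y]$ is closed, $dd^cU$ is the sum of a positive form and of terms involving derivatives of $\chi$. The latter are bounded by $C$, since $|y-a|\ge2$ on the support of $d\chi$. Thus $U_1=U+C(|y-x|^2+|w|^2)$ is plurisubharmonic. It depends on $w$ only through $r=|w|$.

Integration by parts in $s=|y-a|$ gives, with a constant $\gamma>0$ depending on $q$,
\begin{align*}
\gamma U_1(y,r)&=-\int_0^1\Big(\frac{s^2}{s^2+r^2}\Big)^{q+1}n_Y(y,s)\,\frac{ds}s+O(1)\\
&=-\int_r^1n_Y(y,s)\,\frac{ds}s+O(1).
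\end{align*}
Since $n_Y(y,s)$ is non-decreasing in $s$, it follows that
$$
\inf_{0<r<1}\big(\gamma U_1(y,r)-c\log r\big)=-d_c(Y,y)+O(1).
$$
Kiselman's minimum principle \cite{Ki1} says that if a plurisubharmonic function on $B(x,2)\times\{0<|w|<1\}$ depends on $w$ only through $|w|$, then its infimum over $w$ is plurisubharmonic. The lemma follows.
\end{proof}

\subsection{Final argument.}
We rescale the source by a constant multiple of $L$ and rename $L$. We may then suppose that $f$ is holomorphic on $\Delta(0,L+100)$ with $|f'|\le1/100$. Let $\Omega=\{|z|\le L\}$ and put
$$
\delta(z)=-\log\sup_{\Delta(z,1)}|P_f|,\qquad\delta_*=\inf_\Omega\delta.
$$
Proposition \ref{harm} follows from the inequality
\begin{equation}\label{goal}
\sup_\Omega\delta\le L^C(1+\delta_*).
\end{equation}
To prove it, we may assume that $\delta_*$ is finite.

Let $z\in\Omega$, and let $Y$ be as in the previous subsection with $x=f(z)$. The function $h=d_c(Y,f(\cdot))$ is non-negative on $\Delta(z,100)$. By lemma \ref{psh}, it is superharmonic (possibly identically $+\infty$) up to a bounded error. The mean value inequality on discs of radius $40$ gives
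\begin{equation}\label{e4}
\int_{\Delta(z,20)}h\le C\Big(1+\inf_{\Delta(z,20)}h\Big).
\end{equation}
Let $D_c(Y,z)$ be the mean of $h$ over $\Delta(z,1)$. By \eqref{e4}, moving $z$ by at most $10$ changes $1+D_c(Y,z)$ by a bounded factor.

Let $\cN_q(z)$ be the collection of the $q$-dimensional parts of the null Segre sets of $B(f(z),10)$. A \emph{level} is a pair $(q,c)$ with $0\le q<k$ and $c\in\{0,\frac12,1,\dots,c_{\max}\}$. We order levels lexicographically and put
$$
\mu(q,c)=\sup\{D_c(Y,z):z\in\Omega,\ Y\in\cN_q(z)\}.
$$

\begin{lem}\label{start}
We have $\sup_\Omega\delta\le C(1+\max_q\mu(q,0))$.
\end{lem}

\begin{proof}
Suppose that $|P_f|\le\epsilon$ on $\Delta(z,1)$. The function $\Phi(f(a),f(\ol b))$ is holomorphic and bounded for $a,\ol b\in\Delta(z,100)$, and it equals $P_f(a)$ when $b=\ol a$. Apply the two constants theorem successively in the variables $(a+b)/2$ and $(a-b)/2i$. We get $|\Phi|\le C\epsilon^{1/C}$ on $S\times S$, where $S=f(\Delta(z,1))$. Now use lemma \ref{approx} and \eqref{e2}.
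\end{proof}

Note that $\mu(q,c_{\max})=0$. Fix a level $(q,c)$ with $c<c_{\max}$, and assume that
$$
\tau=1+\delta_*+\max_{(q',c')>(q,c)}\mu(q',c')
$$
is finite. We will prove that
\begin{equation}\label{step}
\mu(q,c)\le L^C\tau.
\end{equation}
Descending induction on the level and lemma \ref{start} then give \eqref{goal}.

\begin{lem}\label{gap}
There is a constant $C_1$ such that the following holds. Let $z,z'\in\Omega$ with $|z-z'|\le2$, and let $Y\in\cN_q(z)$ and $Y'\in\cN_q(z')$. If $D_c(Y\sqcap Y',z)>C_1\tau$, then $D_0(Y\ominus Y',z)\le C_1\tau$.
\end{lem}

\begin{proof}
Suppose that both quantities are at least $t$. Let $y\in f(\Delta(z,1))$ and $Ce^{-t/C}<s\le1$. By \eqref{e4} and \eqref{e3} we have $n_{Y\sqcap Y'}(y,s)>c$. By \eqref{e4} and \eqref{e2} we have $n_{Y\ominus Y'}(y,s)\ge3/4$. Hence $n_Y(y,s)\ge c+3/4$, and so
$$\tau\ge D_{c+1/2}(Y,z)\ge t/C-C.$$
Thus $t\le C\tau$.
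\end{proof}

Take $z_0\in\Omega$, $Y_{z_0}\in\cN_q(z_0)$ and a real number $t$ with $C_1\tau<t\le D_c(Y_{z_0},z_0)$. We have to show that $t\le L^C\tau$. For $0\le s\le1$ consider the closed disc
$$\Omega_s=z_0+s(\Omega-z_0).$$
A \emph{continuation} over $\Omega_s$ is a family $Y_z\in\cN_q(z)$, $z\in\Omega_s$, with $Y_{z_0}$ as given, such that
$$
D_c(Y_z\sqcap Y_{z'},z)>C_1\tau\qquad\text{whenever }|z-z'|\le2.
$$
There is one over $\Omega_0=\{z_0\}$.

\begin{lem}\label{deep}
A continuation over $\Omega_s$ satisfies
$$D_c(Y_z,z)\ge\frac t{CL^4}-CL^2\tau\qquad(z\in\Omega_s).$$
\end{lem}

\begin{proof}
Put $h_z=\min\big(t,d_c(Y_z,f(\cdot))\big)$. By \eqref{e1}, lemma \ref{gap} and \eqref{e4},
$$
\int_{\Delta(z,10)}|h_z-h_{z'}|\le C\tau\qquad\text{for }|z-z'|\le2.
$$
Let $g_z$ be the convolution of $h_z$ with a fixed smooth probability density supported in $\Delta$. By lemma \ref{psh}, the Laplacian of $g_z$ is at most $C$. For $|z-z'|\le2$, the $C^2$ norm of $g_z-g_{z'}$ on $\Delta(z,5)$ is at most $C\tau$.

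Let $\Delta(a,R)$ be the open $\frac12$-neighbourhood of $\Omega_s$, so that $R\le L+1$. Choose a maximal $\frac14$-separated subset $\{z_i\}$ of $\Omega_s$. Choose a partition of unity $(\chi_i)$ on $\Delta(a,R)$, subordinate to the discs $\Delta(z_i,1)$ and with absolutely bounded $C^2$ norms. Put $g=\sum\chi_ig_{z_i}\ge0$. For every $z\in\Omega_s$, the $C^2$ norm of $g-g_z$ on $\Delta(z,\frac12)$ is at most $C\tau$. Consequently
$$G(w)=g(w)+C\tau\,(R^2-|w-a|^2)$$
is non-negative and superharmonic on $\Delta(a,R)$. By \eqref{e4}, $G\ge t/C-C\tau$ on $\Delta(z_0,\frac12)$.

Let $z\in\Omega_s$, and let $\phi\colon\Delta(a,R)\lto\Delta$ be a conformal isomorphism with $\phi(z)=0$. Then $|\phi'|\ge1/(4R^2)$. The mean value inequality for $G\circ\phi^{-1}$ gives
$$
G(z)\ge\frac1\pi\int G\,|\phi'|^2\ge\frac t{CL^4}-C\tau.
$$
Finally $G(z)\le g_z(z)+CL^2\tau$ and $g_z(z)\le C\,D_c(Y_z,z)$.
\end{proof}

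\begin{lem}\label{extend}
There is a constant $C_2$ such that a continuation over $\Omega_s$ with $D_c(Y_z,z)\ge C_2\tau$ for all $z\in\Omega_s$ extends to $\Omega_{s'}$, where $s'=\min(1,s+\frac1{2L})$.
\end{lem}

\begin{proof}
For $z'\in\Omega_{s'}$ let $p(z')$ be the nearest point of $\Omega_s$. The map $p$ is $1$-Lipschitz and $|z'-p(z')|\le1$. For $z'\notin\Omega_s$, use lemma \ref{segre} to choose a null Segre set $F$ of $B(f(z'),10)$ containing $Y_{p(z')}\cap B(f(z'),10)$. Let $Y_{z'}$ be its $q$-dimensional part. The set $Y_{p(z')}\ominus Y_{z'}$ lies in the union of the components of $F$ of dimension greater than $q$. So \eqref{e2} and the definition of $\tau$ give
$$
D_0(Y_{p(z')}\ominus Y_{z'},z')\le C\tau.
$$
This holds trivially for $z'\in\Omega_s$ as well.

Now let $z',w'\in\Omega_{s'}$ with $|z'-w'|\le2$, and put $z=p(z')$ and $w=p(w')$. On $B(f(z'),5)$ we have
$$
Y_z\ominus(Y_{z'}\sqcap Y_{w'})\subset(Y_z\ominus Y_{z'})\cup(Y_z\ominus Y_w)\cup(Y_w\ominus Y_{w'}).
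$$
By the preceding inequality, lemma \ref{gap} and \eqref{e4}, each of the three sets on the right has $D_0(\cdot,z')\le C\tau$. Hence \eqref{e1} and \eqref{e4} give
$$
D_c(Y_{z'}\sqcap Y_{w'},z')\ge D_c(Y_z,z)/C-C\tau.
$$
This exceeds $C_1\tau$ if $C_2$ is large enough.
\end{proof}

The constants in lemmas \ref{deep} and \ref{extend} do not depend on $s$. Suppose that $t\ge L^{C_3}\tau$ with $C_3$ large. Applying the two lemmas alternately, we obtain a continuation over $\Omega$ with $D_c(Y_z,z)\ge t/L^C$ for all $z$. By \eqref{e4} and \eqref{e2}, every point of $f(\Delta(z,1))$ is then within $C\exp(-t/L^C)$ of the null set $Y_z$. Since $P$ is Lipschitz, we get $\delta_*\ge t/L^C-C$. So $t\le L^C\tau$ in all cases. This proves \eqref{step}, and with it proposition \ref{harm} and theorem \ref{three}.

\section{Equidistribution and propagation.}\label{sec3}

Fix a non-principal ultrafilter on the positive integers and a sequence $\ell=(\ell_\nu)$ tending to infinity. In this section numbers, discs and holomorphic maps are sequences indexed by $\nu$. Assertions about them are meant for almost all $\nu$, and limits are taken along the ultrafilter. Real analytic functions on tori, integer vectors and exponents do not depend on $\nu$.

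A number $t$ is \emph{moderate} if $|t|\le\ell^j$ for some $j$, and \emph{negligible} if $|t|\le\exp(-\ell^j)$ for every $j$. A closed disc in $\Delta$ is \emph{admissible} if its radius and its distance to $\partial\Delta$ have moderate inverses. A function is \emph{flat} on a disc $b$ if the supremum of its modulus on $b$ is negligible. A holomorphic map $f\colon\Delta\lto\CC^k$ is \emph{tame} if $\log^+\sup_\Delta|f'|$ is moderate. It is \emph{slow} on $b$ if $\sup_b|f'|$ is moderate.

\begin{lem}\label{onevar}
Let $b$ be an admissible disc of radius $r$. Let $g,g_1,\dots,g_s$, with $s$ fixed, be holomorphic functions on $\Delta$ bounded by $\exp(\ell^j)$ for some $j$.
\begin{enumerate}
\item There is a concentric admissible disc $b'$ of radius $r-\eta$, with $\eta>0$ and $1/\eta$ moderate, such that $\sup_b|g|\le2\max(1,\sup_{b'}|g|)$.
\item If $\sup_b|g|$ is not moderate, then $|g|\ge\frac14\sup_b|g|$ on some admissible disc contained in $b$.
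\item Suppose that no $g_i$ is flat on $b$, and let $I$ be a diameter of $b$. There is an admissible disc in $b$, centred on $I$, on which $g_i=\lambda_i(1+o(1))$ uniformly, with constants $\lambda_i$ which are not negligible.
\end{enumerate}
\end{lem}

\begin{proof}
The maximum of $\log^+|g|$ on circles concentric with $b$ is a convex non-decreasing function of the logarithm of the radius. It is moderate on all such circles in $\Delta$, so its slope at radii up to $r$ is moderate. This gives (1). For (2), take a point of $b'$ where $|g|\ge\frac12\sup_b|g|$. By the Schwarz lemma, the disc of radius $\eta/8$ around it has the required property.

For (3), write $g_i=\exp(\ell^j)\,B\,e^h$, where $B$ is a Blaschke product and $\re h\le0$. At some point of $b$ the value of $g_i$ is not negligible. So the sum $\sum(1-|a|)$ over the zeros of $B$ is moderate. By Harnack's inequality, $\re h$ and $h'$ are moderate on $b$. The number of zeros within $\frac12\dist(b,\partial\Delta)$ of $b$ is also moderate. Hence there is a point in the middle half of $I$ whose distance to the zeros of all the $g_i$ has moderate inverse. We have
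$$
\log\frac1{|B(z)|^2}\le\sum_a\frac{1-|a|^2}{|z-a|^2},\qquad
\Big|\frac{B'(z)}{B(z)}\Big|\le\sum_a\frac{1-|a|^2}{|z-a|^2}.
$$
Therefore $\log|g_i|$ and $g_i'/g_i$ are moderate on an admissible disc around that point. It remains to shrink this disc.
\end{proof}

The next lemma is the usual argument with the Bautin ideal (compare \cite{FY}).

\begin{lem}\label{bautin}
Let $P(\theta,y)$ be real analytic on $\TT^p\times\TT^{k-p}$. There are $\theta_1,\dots,\theta_s\in\TT^p$ and a constant $C_P\geq 1$ such that, for all $(\theta,y)$,
$$|P(\theta,y)|+|\nabla_\theta P(\theta,y)|\le C_P\max_j|P(\theta_j,y)|.$$
\end{lem}

\begin{proof}
By compactness it suffices to work near a point $(\theta_0,y_0)$. Let $(\cO,\fm)$ be the local ring of analytic germs at $y_0$. The ideal $I\subset\cO$ generated by all the $P(\theta,\cdot)$ is generated by finitely many $P(\theta_j,\cdot)$. Its image in the finite dimensional space $\cO/\fm^r$ contains every $P(\theta,\cdot)$, hence every derivative $\partial_\theta^\alpha P(\theta_0,\cdot)$. This holds for all $r$. By Krull's intersection theorem in the local ring at $(\theta_0,y_0)$, we get $P=\sum P(\theta_j,y)Q_j(\theta,y)$ with $Q_j$ analytic near that point.
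\end{proof}

For a primitive sublattice $M\subset\ZZ^k$, let $T_M\subset\TT^k$ be the subtorus on which all the characters in $M$ vanish.

\begin{prop}\label{fast}
Let $f$ be tame and let $P$ be real analytic on $\TT^k$. Suppose that $P_f$ is flat on an admissible disc $b$, and that $f$ is not slow on $b$. Then there are a primitive sublattice $M\ne\ZZ^k$ and an admissible disc $b'\subset b$ such that
\begin{enumerate}
\item $\inf_{b'}|f'|$ is not moderate, and $m\cdot f$ is slow on $b'$ for all $m\in M$;
\item the function $\sup_{t\in T_M}|P(\re f+t)|$ is flat on $b'$.
\end{enumerate}
\end{prop}

\begin{proof}
By lemma \ref{onevar}(2) we may assume that $\inf_b|f'|$ is not moderate. For an admissible disc $b'\subset b$, the $m\in\ZZ^k$ for which $m\cdot f$ is slow on $b'$ form a proper primitive sublattice $M(b')$. It can only grow when $b'$ shrinks. After shrinking $b$, we may thus assume that $M(b')$ is the same lattice $M$ for all $b'$. Then (1) holds for every admissible $b'\subset b$.

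Choose coordinates $(\theta,y)$ on $\TT^k$ in which $T_M=\TT^p\times\{0\}$, and write $f=(\varphi,\psi)$ accordingly. The map $\psi$ is slow on $b$. For $m\in\ZZ^p\setminus\{0\}$, the function $m\cdot\varphi$ is slow on no admissible subdisc. Let $\theta_j$ and $C_P$ be given by lemma \ref{bautin}. Choose a real trigonometric polynomial $Q$ on $\TT^p$ which has positive mean and is negative outside the ball of radius $1/(2C_P)$ about $0$.

By lemma \ref{onevar}(3), there is an admissible disc $b''\subset b$ on which $m\cdot\varphi'=\lambda_m(1+o(1))$ for each of the finitely many non-zero frequencies $m$ of $Q$. None of the $\lambda_m$ is moderate. Let $b'$ be the concentric disc of half the radius. By lemma \ref{bautin}, it is enough to show that every $P(\theta_j,\re\psi)$ is flat on $b'$.

Suppose that one of these functions is not negligible at $z_1\in b'$. Choose $\xi$ of modulus one such that the ratios $|\re(\xi\lambda_m)|/|\lambda_m|$ are bounded away from zero. For small real $t$ put
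$$
\theta(t)=\re\varphi(z_1+t\xi),\qquad g_j(t)=P\big(\theta_j,\re\psi(z_1+t\xi)\big).
$$
As $\psi$ is slow, the $g_j$ extend to bounded holomorphic functions on a disc $|t|<\eta$ with $1/\eta$ moderate. We take $\eta$ smaller than the radius of $b'$. Rescale this disc to $\Delta$, and apply lemma \ref{onevar}(3) to those $g_j$ which are not flat on $|t|\le\eta/2$. We obtain a real interval $I$, whose length has moderate inverse, and an index $i$ such that $\inf_I|g_i|$ is not negligible and
$$\max_j|g_j|\le(1+o(1))|g_i|\quad\text{on }I.$$

On $I$ the derivative of $m\cdot\theta(t)$ is $\re(\xi\lambda_m)(1+o(1))$, and $|\lambda_m|\,|I|$ tends to infinity. Taking $m\cdot\theta(t)$ as the variable of integration, we see that the mean of $e^{2\pi\sqrt{-1}\,m\cdot\theta(t)}$ over $I$ tends to zero. So the mean of $Q(\theta(t)-\theta_i)$ over $I$ is positive. Hence $\theta(t)$ is within $1/(2C_P)$ of $\theta_i$ for some $t\in I$. For this $t$, lemma \ref{bautin} gives
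$$
|P_f(z_1+t\xi)|\ge|g_i(t)|-\tfrac12\max_j|g_j(t)|\ge\tfrac13|g_i(t)|.
$$
This is not negligible, which contradicts the flatness of $P_f$.
\end{proof}

We can now pass from derivatives of size $\ell^j$, which are covered by proposition \ref{harm}, to derivatives of size $\exp(\ell^j)$.

\begin{prop}\label{propag}
Let $f$ be tame and let $P$ be real analytic on $\TT^k$. If $P_f$ is flat on one admissible disc, then it is flat on every admissible disc.
\end{prop}

\begin{proof}
We use induction on $k$, the case $k=0$ being trivial. We may assume $|P|\le1$.

Suppose first that there is an admissible disc on which $P_f$ is flat and $f$ is not slow. Apply proposition \ref{fast} and keep the notation of its proof. The functions $P(\theta_j,\re\psi)$ are flat on $b'$. By the induction hypothesis for $\psi$, they are flat on every admissible disc. By lemma \ref{bautin}, so is $P_f$.

We may therefore assume that $f$ is slow on every admissible disc on which $P_f$ is flat. Let $b$ be an admissible disc with $\sup_b|P_f|\le e^{-D}$, where $D>0$ is not moderate. Put $L=\exp\sqrt{\log D\,\log\ell}$. Then $L$ is not moderate, and neither is $D/L^j$ for any $j$.

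Let $b^*\supset b$ be admissible. Consider the increasing family of discs $b_s=(1-s)b+sb^*$ for $0\le s\le1$. Take the largest $s$ for which $|f'|\le L$ on $b_s$. It exists because $f$ is slow on $b$. Apply proposition \ref{harm} on $b_s$. It shows that $P_f$ is flat on the concentric disc whose radius is $1-1/L$ times that of $b_s$. Thus $f$ is slow on this disc. As $L$ is not moderate, lemma \ref{onevar}(1) shows that $f$ is slow on $b_s$ itself. In particular $\sup_{b_s}|f'|<L$, which forces $s=1$. Since $b^*$ is arbitrary, the proposition follows.
\end{proof}

\section{Characterisation of the special locus.}\label{sec4}

Let $Z=\{P=0\}$ be a real analytic subset of $A$. For a real subtorus $T$ put
$$
P_T(x)=\int_TP(x+t)^2\,dt,\qquad Z_T=\{x\in A:x+T\subset Z\}.
$$
The function $P_T$ is real analytic and its zero set is $Z_T$. If $\Lie T$ contains a complex line, then $Z_T\subset\Sp(Z)$. We call $Z$ \emph{irreducible} if it is non-empty and is not the union of two smaller real analytic subsets. The following is the analogue of Kawamata's structure theorem \cite{Ka}.

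\begin{prop}\label{special}
There are finitely many real subtori $T_1,\dots,T_r$, the Lie algebra of each containing a complex line, such that
$$\Sp(Z)=Z_{T_1}\cup\dots\cup Z_{T_r}.$$
In particular, if $Z$ is irreducible and its stabiliser is finite, then $\Sp(Z)\ne Z$.
\end{prop}

\begin{proof}
Let $\Sigma$ be the set of pairs $(x,v)\in A\times\CC^n$ with $|v|=1$ and $x+\pi(\CC v)\subset Z$. It is the common zero set of a family of real analytic functions on a compact manifold. By Noetherianity \cite{Fr}, finitely many of them suffice. So $\Sigma$ is a finite union of connected analytic submanifolds $\Sigma_i$.

Let $T_i$ be the smallest real subtorus whose Lie algebra contains $\CC v$ for all $(x,v)\in\Sigma_i$. For each of the countably many proper subtori $T'\subset T_i$, the condition $\CC v\subset\Lie T'$ defines a closed nowhere dense subset of $\Sigma_i$. By Baire's theorem, $\pi(\CC v)$ is dense in $T_i$ for a dense set of pairs $(x,v)\in\Sigma_i$. For these pairs $x\in Z_{T_i}$, and by continuity this holds on all of $\Sigma_i$. This proves the formula.

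If $Z$ is irreducible and equals $\Sp(Z)$, then $Z=Z_{T_i}$ for some $i$. In that case $Z$ is stable under $T_i$.
\end{proof}

\section{Proof of theorems \ref{main1} and \ref{main2}.}\label{sec5}

We begin with theorem \ref{main2}. Write $Z=\{P=0\}$ and suppose that the theorem fails. Then there are holomorphic discs $g_\nu$ in $Z$ and points $z_\nu\in\Delta$ such that
$$
G_\nu=|g_\nu'(z_\nu)|>\lambda_\nu^{\,\nu},\qquad
\lambda_\nu=\frac{2+\log^+\big(1/\dist(g_\nu(0),\Sp(Z))\big)}{1-|z_\nu|}.
$$
We drop the index $\nu$, and choose a scale as in Borel's growth lemma. Put
$$
a_j=2^j\max(4\lambda,\log G),\qquad r_0=|z|,\qquad r_{j+1}=r_j+1/a_j.
$$
The limit of the $r_j$ is less than $1$. So there is a first $j\ge0$ such that $|g'|\le e^{a_{j+1}}$ on the closed disc of radius $r_{j+1}$. Put $\ell=a_j$, which tends to infinity with $\nu$. The supremum of $|g'|$ on the closed disc of radius $r_j$ is at least $e^\ell$ if $j\ge1$, and at least $G$ if $j=0$. In neither case is it moderate.

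Let $\tilde g$ be a lift of $g$ to $\CC^n$, and put $f(w)=J\tilde g(r_{j+1}w)$. Since $1/\ell\le r_{j+1}\le1$, the map $f$ is tame and is not slow on the admissible disc $|w|\le1-1/\ell$. Moreover $P_f=0$. Proposition \ref{fast} gives a lattice $M$ and an admissible disc $b'$. Let $T=T_M$.

Let $v$ be the limit of the unit vectors $\tilde g'/|\tilde g'|$ at the point corresponding to the centre of $b'$. By proposition \ref{fast}(1), we have $m\cdot Jv=0$ for all $m\in M$. Hence $\CC v\subset\Lie T$, and so $Z_T\subset\Sp(Z)$.

By proposition \ref{fast}(2), the function $P_T(\re f)$ is flat on $b'$. By proposition \ref{propag}, it is flat on every admissible disc. In particular $P_T(g(0))$ is negligible. So $Z_T$ is not empty and, by the \L ojasiewicz inequality, $\dist(g(0),Z_T)$ is negligible. On the other hand
$$\dist(g(0),Z_T)\ge\dist(g(0),\Sp(Z))\ge e^{-\lambda}\ge e^{-\ell}.$$
This contradiction proves theorem \ref{main2}.

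We turn to theorem \ref{main1}. Identify the smallest real weakly special subvariety containing the curve with $\TT^k$. The curve lifts to a harmonic map $\CC\lto\RR^k$, which is the real part of an entire map. By minimality, no non-zero character is constant on it. It therefore remains to prove the following version of Borel's lemma for infinite Fourier series.

\begin{prop}
Let $f\colon\CC\lto\CC^k$ be entire, with $m\cdot f$ non-constant for every $m\in\ZZ^k\setminus\{0\}$. If $P$ is real analytic on $\TT^k$ and $P_f=0$, then $P=0$.
\end{prop}

\begin{proof}
We use induction on $k$, the case $k=0$ being trivial. Let $E=\CC/(\ZZ+i\ZZ)$, and regard $f$ as an entire curve in
$$Z=\{x\in E^k:P(\re x)=0\}.$$
Apply theorem \ref{main2} to the discs $z\mapsto f(a+Rz)$ and let $R$ tend to infinity. We find that $f(a)\in\Sp(Z)$ whenever $f'(a)\ne0$. By proposition \ref{special} and analytic continuation, $f(\CC)\subset Z_T$ for a single subtorus $T\subset E^k$ whose Lie algebra contains a complex line.

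The subtorus $T'=\re T$ of $\TT^k$ then has positive dimension. The function $\int_{T'}P(\cdot+t)^2\,dt$ descends to $\TT^k/T'$ and vanishes on the image of $\re f$. By the induction hypothesis it is identically zero. Hence $P=0$.
\end{proof}

\end{document}
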